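# Submodular Tree Cover by Depth-First Search

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hajiaghayi, Khandekar, Kortsarz and Nutov gave a polynomial-time combinatorial O(log^{2+ε} n · log F)-approximation for Submodular Tree Cover, where F is the value to be covered. We give a short proof from first principles. Recursive greedy is replaced by a depth-first search that keeps a subtree exactly when its gain pays for the single edge above it. The algorithm is deterministic, and the ratio improves to O(log² min{n,F} · log F).

## 1. Introduction

An instance of **Submodular Tree Cover** consists of an undirected graph G = (V,E) on n vertices, nonnegative integer edge costs c, and a value oracle for a nondecreasing submodular function f : 2^V → ℤ. As in [9], we normalize f(∅) = 0. Put F = f(V). The task is to find a cheapest tree T in G with f(V(T)) = F.

We assume that F ≥ 1 and that such a tree exists, and we write OPT for the optimal cost. In the rooted version, T must also contain a given vertex. Logarithms are base 2, and are taken to be at least 1 inside O(·).

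The main algorithmic theorem of Hajiaghayi, Khandekar, Kortsarz and Nutov [9, Theorem 1.3] gives a polynomial-time combinatorial O(log^{2+ε} n · log F)-approximation, for every fixed ε > 0 and polynomially bounded F. We prove the following stronger statement.

**Theorem 1.** Submodular Tree Cover, rooted or not, has a deterministic combinatorial algorithm with approximation ratio

$$32\,\bigl(\lceil\log\min\{n,F\}\rceil+2\bigr)^2\,(1+\log F).$$

Its running time is polynomial in the input size and log F.

### Previous work

Group Steiner Tree is the special case in which f counts how many of k given groups are met. For that case, the LP rounding of Garg, Konjevod and Ravi [7], combined with the random tree embedding of Fakcharoenphol, Rao and Talwar (FRT) [6], gives ratio O(log² n · log k). Chekuri, Even and Kortsarz [3] obtained O(log^{2+ε} n · log k) combinatorially, by recursive greedy.

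Călinescu and Zelikovsky [1] extended the method of [3] to submodular functions, under the name Polymatroid Steiner Tree. They obtained the O(log^{2+ε} n · log F) bound before [9], and the two papers take the same route. Recent work still relies on this algorithm [2, 4], and it is the simplest earlier proof that I know. After the FRT embedding, it needs:

- a height reduction and a degree reduction;
- a geometric search over the value to request from each child;
- a lemma for discarding small subtrees;
- an induction on densities, with an early stopping rule;
- a choice of parameters that makes a recursion exponential in the height run in polynomial time.

Other recursive greedy algorithms [5, 8] achieve better ratios, but take quasi-polynomial time.

### What is new

The main contribution is Lemma 2, which replaces all five ingredients above. Its algorithm visits each node once, and its analysis is one short induction.

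With FRT as a black box, as in the earlier proofs, Section 2 already yields the theorem of [9]; see the remark at the end of Section 3. To remove this black box and the randomness, Section 3 builds a suitable tree directly (Lemma 4). The proof of Theorem 1 therefore uses no outside result.

For Group Steiner Tree, Theorem 1 gives ratio O(log³ k) in general graphs, independent of n. I do not know an earlier polynomial-time bound of this form.

Section 4 derives the result of [9] on capacitated network design and gives a shorter verification of its hardness reduction. The separate results of [9] on point-to-point connection are not treated here.

**Borrowed ideas.** On a star, our algorithm is the familiar threshold greedy algorithm [12]. Evaluating each recursive call against what earlier calls collected is standard in recursive greedy [5]. Trees containing several copies of a vertex, analyzed through an Euler tour, appear in [10]. Our clustering is a form of ball carving, as in sparse covers [13], with densest balls taken first, as in the deterministic version of FRT.

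## 2. Trees

Let H be a rooted tree. Each node v has a weight w(v) ≥ 0, to be thought of as the cost of the edge to its parent. A *subtree at v* is a connected set of nodes whose highest node is v. A *rooted subtree* is a subtree at the root.

Let g be a nondecreasing submodular function on sets of nodes, and write g(X | A) = g(X ∪ A) − g(A). This marginal value is subadditive in X and nonincreasing in A.

Fix a price p > 0 per unit of value. In the following procedure, A is the set of nodes held so far.

```
Try(v, A):
    C := {v}
    for each child u of v:
        C := C ∪ Try(u, A ∪ C)
    if p · g(C | A) ≥ w(v) then return C else return ∅
```

The output is either empty or a subtree at v. The test compares the gain of all of C with the weight of v alone. Thus a unit of gain is spent at most once per level, and a rejection at v loses less than w(v)/p in value. The next lemma makes this precise.

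**Lemma 2.** Suppose every downward path from v has at most h nodes, and let P = Try(v, A). Then:

(a) w(P) ≤ h · p · g(P | A);

(b) p · g(Q | A ∪ P) ≤ w(Q) for every subtree Q at v.

*Proof.* We use induction from the leaves. Let u₁, …, u_k be the children of v in the order visited, with k = 0 for a leaf. Let P_j be the set returned for u_j, and put

$$A_j=A\cup\{v\}\cup P_1\cup\dots\cup P_j .$$

Then P_j = Try(u_j, A_{j−1}), and the final value of C satisfies A ∪ C = A_k.

(a) This is trivial if P = ∅. Otherwise P = C and w(v) ≤ p · g(C | A). By induction and telescoping,

$$w(C)\le p\,g(C\mid A)+(h-1)\,p\sum_j\bigl(g(A_j)-g(A_{j-1})\bigr)\le h\,p\,g(C\mid A).$$

(b) Write Q = {v} ∪ Q₁ ∪ … ∪ Q_k, where each Q_j is empty or a subtree at u_j. Since v ∈ C and A_j ⊆ A ∪ C, submodularity and induction give

$$p\,g(Q\mid A\cup C)\le\sum_j p\,g(Q_j\mid A_j)\le\sum_j w(Q_j)=w(Q)-w(v).$$

If P = C, we are done. Otherwise P = ∅ and p · g(C | A) < w(v), so

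$$p\,g(Q\mid A)\le p\,g(C\mid A)+p\,g(Q\mid A\cup C)\le w(Q).\qquad\blacksquare$$

To cover everything, we repeat the search and double the price each time.

**Corollary 3.** Let H have at most h levels, and let g take values in {0, 1, …, F}. Suppose we are given W > 0 such that some rooted subtree Q has g(Q) = F and w(Q) ≤ W. Then ⌊log F⌋ + 1 searches find a rooted subtree S with

$$g(S)=F\quad\text{and}\quad w(S)\le 2hW(1+\log F).$$

*Proof.* Let S₀ = ∅. For t = 1, …, ⌊log F⌋ + 1, compute P_t = Try(root, S_{t−1}) at price p_t = 2^t W/F, and put S_t = S_{t−1} ∪ P_t. By Lemma 2(b),

$$F-g(S_t)\le g(Q\mid S_t)\le W/p_t=F/2^t .$$

The bound F − g(S_t) ≤ F/2^t also holds for t = 0. Hence Lemma 2(a) gives

$$w(P_t)\le h\,p_t\cdot F/2^{t-1}=2hW .$$

After the last search, F − g(S_t) is a nonnegative integer less than 1, so it is 0. ∎

## 3. Graphs

Let d be the shortest-path distance in G, and let B(x,r) = {y : d(x,y) ≤ r}.

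We build a shallow tree H in which each node v carries a label π(v) ∈ V. Labels may repeat. The root has weight 0, and the weight of any other node is the distance between its label and its parent's label. Given a rooted subtree S, take the corresponding shortest paths and a spanning tree of their union. This is a tree in G that contains π(S) and costs at most w(S).

The next lemma provides the converse direction.

**Lemma 4.** Given s ∈ V, R > 0 and an integer L ≥ 0, we can build such a tree H with root label s, L + 2 levels, and at most 3 · 2^L n⁴ nodes. The time is polynomial in the input size and 2^L, and H has the following property.

Let T be a tree in G that contains s and costs less than R/4. Let U be a nonempty set of at most 2^L vertices of T. Then some rooted subtree Q of H satisfies U ⊆ π(Q) and w(Q) ≤ (2L+1)R.

*Proof.* **Construction.** Put r_i = R/2^i. Each node v at level i ≤ L has a nonempty *cluster* X_v ⊆ B(π(v), r_i). The root is at level 0 and has cluster B(s,R).

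If v is at level i < L, set Y := X_v and repeat the following steps until Y is empty:

1. Choose y ∈ Y maximizing |Y ∩ B(y, r_i/4)|.
2. Give v a child with label y and cluster Y ∩ B(y, r_i/2).
3. Delete B(y, r_i/4) from Y.

If v is at level L, give it one leaf child labeled x for each x ∈ X_v.

In both cases the labels of the children lie in X_v. So every child of a level-i node has weight at most r_i.

**Size.** For v at level i ≤ L, define

$$m(v)=\max_{x\in X_v}|X_v\cap B(x,r_i/2)|,\qquad \varphi(v)=|X_v|\cdot m(v).$$

Suppose i < L, and let u be the j-th child of v. Step 2 gives |X_u| ≤ m(v).

At the start of each of the first j iterations, Y contains X_u. Since r_{i+1}/2 = r_i/4, the greedy choice deletes at least m(u) vertices in each of these iterations. Hence m(u) ≤ |X_v|/j.

Multiplying the two bounds gives φ(u) ≤ φ(v)/j. As Σ 1/j² < 2, the sum of φ² over a level at most doubles from one level to the next. On level i it is therefore at most 2^i n⁴. This sum bounds the number of nodes on level i, and for i = L it also bounds the number of leaves. The total is at most 3 · 2^L n⁴.

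**The subtree Q.** We first observe:

(∗) If v is at level i < L, then every nonempty Z ⊆ X_v of diameter at most r_i/4 lies in the cluster of a child of v.

Indeed, consider the first iteration that deletes a vertex of Z. At its start Z ⊆ Y, and the triangle inequality gives Z ⊆ B(y, r_i/2).

Now walk around T at unit speed, using each edge twice. Give each vertex of U the time of its first visit, a number in [0, R/2). For 0 ≤ i ≤ L, cut this interval into 2^i equal half-open parts. This partitions U into at most 2^i nonempty *level-i pieces*, each of diameter at most R/2^{i+1}. Each partition refines the previous one.

Assign the level-0 piece U to the root, whose cluster contains it. Suppose a piece at level i < L has been assigned to a node v whose cluster contains it. Its subpieces at level i+1 have diameter at most r_i/4. By (∗), we can assign each of them to a child of v whose cluster contains it. Finally, for each x ∈ U, take the leaf labeled x below the node assigned to its level-L piece.

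The chosen nodes form a rooted subtree Q with U ⊆ π(Q). Each level i = 1, …, L contributes weight at most 2^i r_{i−1} = 2R. The leaves contribute at most 2^L r_L = R. ∎

**Proof of Theorem 1.** We detect and solve the case OPT = 0 by testing the components of the subgraph of zero-cost edges. So assume OPT ≥ 1. Put L = ⌈log min{n,F}⌉ and h = L + 2.

Try every s ∈ V (only the given root in the rooted version) and every R = 1, 2, 4, … up to 8c(E). For each pair:

1. Build H by Lemma 4. It has O(n⁵) nodes.
2. Run the searches of Corollary 3 with W = 2hR and g(S) = f(π(S)).
3. Map the result back to a tree in G.

Return the cheapest feasible tree found. This takes polynomial time. The function g is nondecreasing, and it is submodular because f is nondecreasing and submodular and π(S ∩ S′) ⊆ π(S) ∩ π(S′).

Let T be an optimal tree. Scan its vertices, keeping a vertex if it increases the value of those already kept. The kept set U has at most min{n,F} ≤ 2^L elements, because f is integral. Every other vertex of T has zero marginal value over U, so f(U) = F.

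Consider a trial with s ∈ V(T) and 4·OPT < R ≤ 8·OPT. Lemma 4 gives a rooted subtree Q with g(Q) = F and w(Q) ≤ W. By Corollary 3, this trial yields a feasible tree of cost at most

$$2hW(1+\log F)\le 32\,h^2(1+\log F)\cdot\mathrm{OPT}.\qquad\blacksquare$$

**Remark (using FRT instead of Lemma 4).** Given an n-point metric with aspect ratio Δ, FRT [6] samples in polynomial time a tree of depth O(log Δ) whose leaves are the points. No distance shrinks, and each distance grows by a factor O(log n) in expectation.

With s and R as above, apply this to B(s,R) after adding R/n to all distances between distinct points. Then Δ = O(n), and T still has length O(R). Root the sampled tree at s; it has O(log n) levels. By Markov's inequality, with probability at least 1/2 the subtree spanning V(T) has weight O(R log n). In that case Corollary 3, with g(S) = f(S ∩ V), finds a cover of weight O(R log² n · log F). A walk around this cover maps back to G at no more than twice that cost. This already proves Theorem 1.3 of [9].

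## 4. Capacitated network design

Both reductions in this section are from [9].

In **Connected Cap-SNDP**, each edge is either a *cost edge*, with infinite capacity, or a *capacity edge*, with zero cost and integer capacity. We are given a sink t and sources s_i with integer requirements ρ_i. We must buy a cheapest connected subgraph of cost edges containing t so that, together with the capacity edges, every s_i–t cut has capacity at least ρ_i. Dropping the connectedness condition gives a special case of Cap-SNDP.

**Corollary 5** (strengthening [9, Theorem 1.2]). Connected Cap-SNDP has a deterministic polynomial-time combinatorial O(log² n · log Σρ_i)-approximation.

*Proof.* In the graph of capacity edges, let κ_i(S) be the minimum capacity of a cut δ(C) with S ⊆ C ⊆ V∖{s_i}. Set κ_i(S) = ∞ if s_i ∈ S. The function f_i = min{ρ_i, κ_i} is nondecreasing and can be evaluated by one minimum-cut computation.

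To check submodularity, fix sets S and S′. If either has f_i-value ρ_i, the submodular inequality follows from monotonicity. Otherwise, let C and C′ be minimizers for S and S′. Then C ∩ C′ and C ∪ C′ are admissible for S ∩ S′ and S ∪ S′, so the inequality follows from the submodularity of cuts.

Put f = Σ f_i, so that f(∅) = 0 and F = Σρ_i. A finite cut cannot split a bought tree. Hence a tree of cost edges with vertex set S ∋ t is feasible exactly when f(S) = F. Apply the rooted version of Theorem 1 to the graph of cost edges. ∎

For the hardness result we use, as [9] does, the theorem of Halperin and Krauthgamer [11]. For every fixed ε > 0, Group Steiner Tree on inputs of size N has no polynomial-time log^{2−ε} N approximation, unless NP has quasi-polynomial Las Vegas algorithms.

**Proposition 6** ([9, Theorem 1.1]). Under the same assumption, Connected Cap-SNDP and Cap-SNDP are Ω(log^{2−ε} n)-hard to approximate, even with one source and one sink.

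*Proof.* Take a Group Steiner Tree instance with nonempty groups S_i of sizes m_i. By trying all roots, we may assume that the tree must contain a given vertex t. Give the original edges infinite capacity, and add a source s with requirement Σm_i. For each group i, add a vertex z_i and the following zero-cost edges:

- sv and vz_i, each of capacity 1, for every v ∈ S_i;
- z_i t, of capacity m_i − 1.

Parallel edges may be merged by adding their capacities.

Consider an s–t cut with a vertices of S_i on the side of t. The edges added for group i contribute m_i if z_i is on the side of t, and m_i − 1 + 2a otherwise. Their least contribution is thus m_i if a ≥ 1, and m_i − 1 if a = 0.

Let K be the component of t among the bought original edges. Every finite cut has K on the side of t, and all other original vertices may be placed on the side of s. So the minimum cut equals Σm_i minus the number of groups missed by K.

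The requirement is therefore met exactly when K meets every group. Bought edges outside K can be discarded, so the reduction preserves cost with or without the connectedness condition. It has polynomial size, and the claim follows from [11]. ∎
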